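\documentclass[11pt]{article}
\usepackage[a4paper,width=147mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\arabic*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\bG}{\mathbf G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fL}{\mathfrak L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\tH}{\widetilde H}
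\newcommand{\BM}{\mathrm{BM}}
\newcommand{\tr}{\mathsf T}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}

\title{On the Calegari--Emerton conjecture for hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Calegari--Emerton conjecture predicts that the completed homology of a $p$-adic congruence tower of hyperbolic $d$-manifolds vanishes above degree $\lfloor d/2\rfloor$ and has large codimension below it. It is the counterpart, for congruence towers, of the twisted Singer conjecture for infinite cyclic covers. We prove it, with $p$ inverted, for all arithmetic hyperbolic manifolds of simplest type, closed or cusped, in every dimension and for every prime. Our codimension bounds are stronger than the predicted ones. The vanishing and the predicted lower bounds also hold for arithmetic manifolds of quaternionic type. Finally, we show that the integral conjecture is equivalent to the sublinear growth of one mod $p$ Betti number in each odd dimension.
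\end{abstract}

\section{Introduction}

The $L^2$-Betti numbers of a finite-volume hyperbolic $d$-manifold $M$ vanish in every degree other than $d/2$, as Singer's conjecture predicts~\cite{dodziuk,cg}. When $d$ is odd nothing is left, and one looks for a finer invariant, which should live in the lower middle degree
\[
n=\lfloor d/2\rfloor .
\]
For infinite cyclic covers, this expectation is the \emph{twisted Singer conjecture}, which Chen~\cite{chen} proved for closed congruence manifolds of simplest type. It says that the homology of $M$ with coefficients in a certain skew Laurent polynomial ring is concentrated in degree $n$, where it is a torsion module.

An arithmetic manifold $M=\Gamma\backslash\HH^d$ also has a canonical infinite cover for each prime $p$: the limit of its $p$-adic congruence tower. Let $\overline\Gamma$ be the closure of $\Gamma$ in the $p$-adic points of the ambient algebraic group. A descending basis of open normal subgroups of $\overline\Gamma$ gives finite covers $M_j=\Gamma_j\backslash\HH^d$, and the \emph{completed homology} of $M$ is
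\[
\tH_i=\varprojlim_j H_i(M_j;\ZZ_p).
\]
Its Borel--Moore variant $\tH_i^\BM$ is defined in the same way, and differs from it only when $M$ has cusps. Both are finitely generated modules over the Iwasawa algebra $\ZZ_p[[\overline\Gamma]]$. The size of such a module is measured by its \emph{codimension} (see Section~\ref{sec:iwasawa}); for instance, it is torsion exactly when its codimension is at least $1$. The expected picture is the following.

\begin{conj}[{Calegari--Emerton~\cite[Conjecture~1.5]{ce}}]\label{conj:ce}
Both for completed homology and for its Borel--Moore variant:
\begin{enumerate}
\item $\tH_i=0$ for $i>n$;
\item $\codim \tH_i>d-n-i$ for $i<n$;
\item $\tH_n$ has no $p$-torsion, and $\codim\tH_n=d-2n$.
\end{enumerate}
\end{conj}

In the notation of~\cite{ce}, we have $q_0=n$ and $l_0=d-2n$. The adelic modules considered there are finite direct sums of modules induced from ours. For odd $d$, the conjecture singles out a torsion module in degree $n$, just as the twisted Singer conjecture does.

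Calegari and Emerton formulated their conjecture for all semisimple groups. It is a basic structural prediction in the $p$-adic Langlands program, and is used as a hypothesis, for example, in~\cite{gn}. Most of what is known concerns Shimura varieties, where $p$-adic geometry is available. Following Scholze~\cite{scholze}, Hansen and Johansson~\cite{hj} proved it, with a weak inequality in (2), for Shimura varieties of pre-abelian type. Rodr\'iguez Camargo~\cite{rc} proved the vanishing statement with $p$ inverted for all Shimura varieties; see also~\cite{lanpan}. Hyperbolic manifolds of dimension $d\ge3$ have no such structure. For them, it was known that $\tH_i$ is torsion for $i\neq d/2$~\cite{ce-annals,blls}. Together with Poincar\'e duality, this gives the conjecture with $p$ inverted for $d\le3$ (compare~\cite{ce-3}), and part (1) with $p$ inverted for $d=4$. We know of no earlier result on Conjecture~\ref{conj:ce} that goes beyond such formal consequences.

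In this article, we prove the conjecture with $p$ inverted in all dimensions. We say that $M$ is of \emph{type I}, or of simplest type, if it is defined by a quadratic form, and of \emph{type II} if it is defined by a skew-Hermitian form over a quaternion division algebra $D$ (see Section~\ref{sec:arith}). For $d\ge4$, every arithmetic hyperbolic $d$-manifold is finitely covered by one of these, except for the trialitarian manifolds in dimension $7$. Only type I occurs when $d$ is even~\cite{limillson}. We do not assume that $\Gamma$ is cocompact or a congruence subgroup.

\begin{thm}\label{thm:main}
Let $M$ be an arithmetic hyperbolic manifold of type I or II and of dimension $d\ge2$, and let $p$ be any prime. Write $H_i$ for either $\tH_i[1/p]$ or $\tH_i^\BM[1/p]$. Then:
\begin{enumerate}
\item $H_i=0$ for $i>n$;
\item $\codim H_i>d-n-i$ for $i<n$;
\item every nonzero submodule of $H_n$ has codimension $d-2n$;
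\item $H_n\ne0$, provided that $M$ is of type I or that $D$ splits at all primes above $p$.
\end{enumerate}
\end{thm}

The proviso in (4) excludes only finitely many primes for each manifold of type II. The theorem is deduced from a lower bound which is stronger than the conjectured one.

\begin{thm}\label{thm:bound}
In the same setting, for $2i<d$ we have
\[
\codim\tH_i[1/p]\ \ge\
\begin{cases}
2(d-2i)-1 & \text{in type I},\\
d-2i & \text{in type II}.
\end{cases}
\]
\end{thm}

The vanishing statement has a consequence that can be stated without Iwasawa algebras.

\begin{cor}\label{cor:cycles}
Let $M$ be as above, let $i>d/2$ and let $r\ge1$. For all large $j$, every integral $i$-cycle in $M_j$ projects to a class divisible by $p^r$ in $H_i(M;\ZZ)/\mathrm{torsion}$.
\end{cor}

We do not prove the part of Conjecture~\ref{conj:ce} that concerns $p$-torsion. We do show that it is equivalent to a mod $p$ form of the ordinary Singer conjecture along the tower, in a single degree.

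\begin{thm}\label{thm:integral}
Fix a prime $p$, a totally real field $k$, and either $D=k$ or a quaternion division algebra $D$ over $k$ that splits at all real places and at all primes above $p$. Conjecture~\ref{conj:ce} holds for all manifolds defined over $(k,D)$ if and only if those of odd dimension $2n+1\ge3$ satisfy
\[
\lim_{j\to\infty}\frac{b_n(M_j;\FF_p)}{[\Gamma:\Gamma_j]}=0 .
\]
\end{thm}

The proof of Theorem~\ref{thm:bound} is an induction on the dimension. Rational totally geodesic subspaces of codimension $1$ or $2$ are dense, and this makes the complex of their transverse intersections highly connected. As a result, $\tH_i$ is assembled from modules induced from totally geodesic submanifolds. By itself, this only shows that $\tH_i$ is no larger than those modules. The main new point is that the subspaces may also be required to lie in any prescribed $p$-adic open set. The characteristic variety of $\tH_i$ must then satisfy equations coming from stabilizers in every $p$-adic position, and this raises its codimension at each step. The only analytic input is the $L^2$-acyclicity of odd-dimensional hyperbolic manifolds.

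The idea of controlling an infinite cover through totally geodesic submanifolds is taken from~\cite{chen}. Related uses of hypersurfaces appear in the Lefschetz properties of Bergeron~\cite{bergeron} and in the inductive approach of Okun and Schreve~\cite{os} to the Singer conjecture. Passing from stabilizers to the whole group through a highly connected complex is the method of homological stability, and was applied to homology growth in~\cite{abfg}. For characteristic varieties of Iwasawa modules we follow Ardakov and Wadsley~\cite{aw}.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects background on Iwasawa algebras, arithmetic manifolds and completed homology. Section~\ref{sec:char} contains the $p$-adic part of the argument, which produces the gain in codimension. Section~\ref{sec:complex} contains the real part, namely the connectivity of the complex of transverse subspaces. The two are combined in Section~\ref{sec:proofs}, where the results above are proved.

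\section{Preliminaries}\label{sec:prelim}

Throughout, $R$ is either $\QQ_p$ or $\FF_p$. The case $R=\FF_p$ is included for the sake of Theorem~\ref{thm:integral}. We let $F$ be an algebraic closure of $\FF_p$.

\subsection{Iwasawa algebras}\label{sec:iwasawa}

For a compact $p$-adic analytic group $K$, put $\Lambda(K)=R\otimes_{\ZZ_p}\ZZ_p[[K]]$. This is a Noetherian ring. Modules are left modules, and right modules are converted to left ones by $g\mapsto g^{-1}$.

\begin{defin}
The \emph{codimension} of a finitely generated module $N$ over a Noetherian ring $A$ is the least $a$ such that $\Ext^a_A(N,A)\neq0$. The zero module has codimension $\infty$.
\end{defin}

We use the following standard facts; see~\cite{ab}, \cite[Sections~2 and~3]{aw} and~\cite{levasseur}. For uniform pro-$p$ groups we refer to~\cite{ddms}.

\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} If $K'\le K$ is closed, then $\Lambda(K)$ is faithfully flat over $\Lambda(K')$, so induction from $K'$ preserves codimension. Restriction to an open subgroup also preserves codimension. The trivial module $R$ has codimension $\dim K$.
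\item\label{I2} If $K$ is uniform, then $\Lambda(K)$ and $\ZZ_p[[K]]$ are Auslander regular domains. Over such a ring $A$:
\begin{itemize}
\item $\codim N=\min(\codim N',\codim N/N')$ for every submodule $N'\le N$;
\item $\codim\Ext^a_A(N,A)\ge a$ for every $a$;
\item if $\codim N=c$, every nonzero submodule of $\Ext^c_A(N,A)$ has codimension $c$;
\item the cokernel of an injective endomorphism of $N\ne0$ has larger codimension than $N$;
\item $N$ is torsion if and only if $\codim N\ge1$.
\end{itemize}
\item\label{I3} Let $K$ be uniform with Lie lattice $\fL$, and put $\bar\fg=\fL/p\fL\simeq K/K^p$. The graded ring of $\FF_p[[K]]$ with respect to the augmentation ideal is the polynomial ring $\Sym\bar\fg$. For a finitely generated $\FF_p[[K]]$-module $N$, the \emph{characteristic variety} $\Ch N$ is the support of $\gr N$ in the affine space $\bar\fg^*=\Hom(\bar\fg,F)$, for any good filtration of $N$. We have
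\begin{equation}\label{eq:ch}
\Ch N=\Ch N'\cup\Ch(N/N'),\qquad \codim N=\codim\Ch N .
\end{equation}
\end{enumerate}

\begin{lemma}\label{lem:modp}
Let $K$ be uniform, $A=\ZZ_p[[K]]$ and $\Omega=\FF_p[[K]]$. Let $N$ be a finitely generated $A$-module, and let $c$ be the codimension of $N/pN$ over $\Omega$. Then $\codim N\ge c$. If $N$ has no $p$-torsion, then $\codim N=\codim N[1/p]=c$.
\end{lemma}
\begin{proof}
By the Rees lemma, the codimension of an $\Omega$-module over $A$ exceeds its codimension over $\Omega$ by one. Suppose first that $N\neq0$ has no $p$-torsion. There is a long exact sequence
\[
\cdots\to\Ext_A^a(N,A)\xrightarrow{\,p\,}\Ext_A^a(N,A)\to\Ext^a_\Omega(N/pN,\Omega)\to\Ext_A^{a+1}(N,A)\to\cdots .
\]
It shows that $\Ext^a_A(N,A)=0$ for $a<c$, by Nakayama's lemma, and that $\Ext^c_A(N,A)$ has no $p$-torsion. The latter module is nonzero, because~\ref{I2} applied to multiplication by $p$ gives $\codim N<c+1$. This proves the second statement.

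In general, let $N'$ be the $p$-power torsion submodule of $N$. Then $N/N'$ has codimension at least $c$ by the first case. The module $N'$ has a finite filtration by quotients of $N'/pN'\subseteq N/pN$, so it has codimension at least $c+1$.
\end{proof}

For $R=\QQ_p$ and a finitely generated $\Lambda(K)$-module $N$, choose a finitely generated $\ZZ_p[[K]]$-submodule $N^\circ$ spanning $N$, and set $\Ch N=\Ch(N^\circ/pN^\circ)$. This does not depend on the choice. Indeed, it suffices to compare $N_1$ and $N_2$ with $pN_1\subseteq N_2\subseteq N_1$, and then both reductions are built from $N_1/N_2$ and $N_2/pN_1$. With this definition, \eqref{eq:ch} also holds for $R=\QQ_p$: for the first formula, use the intersection of $N^\circ$ with $N'$ and its image in $N/N'$; the second is Lemma~\ref{lem:modp}.

\subsection{Arithmetic hyperbolic manifolds}\label{sec:arith}

Let $k$ be a totally real number field, with a distinguished embedding $k\subset\RR$. Let $V=D^m$ be a right vector space over $D$ with a nondegenerate form $h$, of one of two kinds.
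\begin{description}
\item[Type I.] $D=k$, with the trivial involution, and $h$ is symmetric. We put $\beta=1$.
\item[Type II.] $D$ is a quaternion division algebra over $k$, split at all real places, with its canonical involution, and $h$ is skew-Hermitian. We put $\beta=2$.
\end{description}
At each real place, $D$ becomes a $\beta\times\beta$ matrix algebra, and $h$ corresponds to a real quadratic form in $d+1=\beta m$ variables, determined up to a scalar. We assume that this form has signature $(d,1)$ at the distinguished place and is definite at the others. Thus
\[
V\otimes_k\RR=\Hom(\RR^\beta,\RR^{d,1}),
\]
and each $v\in V$ has an image $P_v\subseteq\RR^{d,1}$. Two vectors are orthogonal for $h$ exactly when their images are orthogonal.

Let $\bG=\mathrm{SU}(V,h)$, so that $\bG(\RR)=\mathrm{SO}(d,1)$. A \emph{manifold defined over $(k,D)$} is a quotient $M=\Gamma\backslash\HH^d$, where $\Gamma\le\bG(k)$ is a torsion-free arithmetic subgroup contained in the identity component of $\mathrm{SO}(d,1)$. It is orientable and has finite volume. We require $d\ge2$ in type I. In type II we also allow $d=1$ for the sake of the induction. In that case $\bG$ is the norm one torus of a quadratic subfield of $D$, and $\Gamma\simeq\ZZ$ by Dirichlet's unit theorem.

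\begin{defin}
A vector $v\in V$ is \emph{positive} if $P_v$ is positive definite of dimension $\beta$. A finite set $\sigma$ of positive vectors is \emph{transverse} if the sum of the subspaces $P_v$, for $v\in\sigma$, is direct and positive definite.
\end{defin}

If $\sigma$ is transverse, the subgroup of $\bG$ fixing each of its elements is the special unitary group of $\sigma^\perp\subseteq V$. Hence the pointwise stabilizer $\Gamma_\sigma\le\Gamma$ is the group of a manifold defined over $(k,D)$, of dimension $d-\beta|\sigma|$, whenever this dimension is in the allowed range.

\subsection{Completed homology}\label{sec:completed}

Write $k_p$, $D_p$, $V_p$ for the tensor products of $k$, $D$, $V$ with $\QQ_p$ over $\QQ$. Let $\fg$ be the $\QQ_p$-Lie algebra of $\bG(k_p)$, and let $\overline\Gamma$ be the closure of $\Gamma$ in $\bG(k_p)$. For $d\ge2$, strong approximation for the spin group~\cite[Theorem~7.12]{pr} shows that $\overline\Gamma$ is open, so
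\begin{equation}\label{eq:dim}
\dim\overline\Gamma\ge d(d+1)/2 .
\end{equation}

The manifold $M$ is the interior of a compact manifold $\overline M$, whose boundary components are flat. Since inverse limits of compact modules are exact, $\tH_i$ and $\tH_i^\BM$ are the homology groups of $\overline M$ and of $(\overline M,\partial\overline M)$ with coefficients in $\ZZ_p[[\overline\Gamma]]$. From now on we write
\[
H_i=H_i(\overline M;\Lambda(\overline\Gamma))=H_i(\Gamma;\Lambda(\overline\Gamma)),\qquad
H_i^\BM=H_i(\overline M,\partial\overline M;\Lambda(\overline\Gamma)).
\]
For $R=\QQ_p$, these are $\tH_i[1/p]$ and $\tH_i^\BM[1/p]$.

Suppose that $d\ge2$. Let $\fL\subset\fg$ be the multiple of any given lattice by a large power of $p$. Then $[\fL,\fL]\subseteq p^2\fL$, and $K=\exp\fL$ is a uniform open subgroup of $\overline\Gamma$ with Lie lattice $\fL$. Replacing $\Gamma$ by $\Gamma\cap K$ amounts to restricting all the modules above to $K$. We may therefore assume that $\overline\Gamma=K$, and we then abbreviate $\Lambda=\Lambda(K)$.

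By~\cite[Section~2]{blls}, the rank of $H_i$ over $\Lambda$ is
\begin{equation}\label{eq:rank}
\lim_{j\to\infty}b_i(M_j;R)/[\Gamma:\Gamma_j].
\end{equation}
For $R=\QQ_p$, this limit is $b_i^{(2)}(\widetilde M)$ by L\"uck's approximation theorem~\cite{lueck}, and so it vanishes when $d$ is odd~\cite{dodziuk,cg}. Hence the following condition on $(k,D,p)$ always holds for $R=\QQ_p$:
\begin{equation}\label{eq:T}
\tag{$\mathrm T_R$}
\text{$H_n$ is torsion for every manifold over $(k,D)$ of dimension $2n+1\ge3$.}
\end{equation}

Poincar\'e--Lefschetz duality and universal coefficients give two spectral sequences~\cite{ce}:
\begin{equation}\label{eq:duality}
\Ext^a_\Lambda(H_i,\Lambda)\Longrightarrow H^\BM_{d-a-i},\qquad
\Ext^a_\Lambda(H_i^\BM,\Lambda)\Longrightarrow H_{d-a-i}.
\end{equation}
In both, the differential on page $r\ge2$ goes from position $(a,i)$ to position $(a+r,i-r+1)$.

\begin{lemma}\label{lem:boundary}
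Suppose that $M$ has cusps. Then $H_0^\BM=0$. The map $H_i\to H_i^\BM$ is an isomorphism for $i\ge2$. For $i=1$, it is injective with cokernel of codimension at least $d-1$.
\end{lemma}
\begin{proof}
Let $P\le\Gamma\le K$ be a cusp subgroup. Every $\gamma\in P$ has a unipotent power, so $\log\gamma$ is nilpotent and $\gamma$ is itself unipotent. Thus $P\simeq\ZZ^{d-1}$. The logarithms of a basis of $P$ are rational and independent over $\QQ$, hence over $\QQ_p$. So they give an identification $\overline P\simeq\ZZ_p^{d-1}$.

Now $H_*(P;\Lambda(\overline P))$ is the Koszul homology of a regular sequence, and equals $R$ in degree $0$ and zero elsewhere. By~\ref{I1}, the homology of $\partial\overline M$ with coefficients in $\Lambda$ is concentrated in degree $0$, where it has codimension $d-1$. The lemma follows from the long exact sequence of the pair.
\end{proof}

\section{Stabilizers and characteristic varieties}\label{sec:char}

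In this section $d\ge2$. We say that we are in the \emph{split case} if $M$ is of type II and $D_p\simeq\mathrm M_2(k_p)$. We put
\[
\kappa=3\ \text{ in the split case},\qquad \kappa=2\ \text{ otherwise}.
\]
A vector $w\in V_p$ is \emph{unimodular} if it is part of a $D_p$-basis. Every nonzero vector of $V$ is unimodular. We write $\fh_w=\{Y\in\fg\mid Yw=0\}$ for the Lie algebra of the stabilizer of $w$.

\subsection{Choice of a lattice}

Write $h(v,v')=v^*Jv'$, where $J^*=\varepsilon J$ and $\varepsilon=\pm1$. Then $\fg$ consists of the matrices $Y\in\mathrm M_m(D_p)$ with $Y^*J+JY=0$. The substitution $X=JY$ gives linear identifications
\begin{equation}\label{eq:model}
\fg=\{X\in\mathrm M_m(D_p)\mid X^*=-\varepsilon X\},\qquad \fh_w=\{X\in\fg\mid Xw=0\}.
\end{equation}

\begin{lemma}\label{lem:coords}
For some $\ell$ and $T$, the $\QQ_p$-vector space $\fg$ can be identified with a space of tuples $(X_1,\dots,X_T)$ of $\ell\times\ell$ matrices over $\QQ_p$, in which each $X_t$ ranges over either the symmetric or the skew-symmetric matrices, so that the following holds.
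\begin{enumerate}
\item If $\lambda\in\ZZ_p^\ell$ is nonzero modulo $p$, there is a unimodular $w$ such that every element of $\fh_w$ satisfies $X_t\lambda=0$ for all $t$.
\item In the split case, if $\lambda,\lambda'\in\ZZ_p^\ell$ are independent modulo $p$, there is a unimodular $w$ such that every element of $\fh_w$ satisfies $X_t\lambda=X_t\lambda'=0$ for all $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Outside the split case, choose a $\QQ$-basis $(a_t)$ of $D$ with $a_t^*=\pm a_t$, and expand $X=\sum_tX_ta_t$ with $X_t\in\mathrm M_m(\QQ_p)$. The condition in~\eqref{eq:model} says that each $X_t$ is symmetric or skew-symmetric, with a sign depending only on $t$. We take $\ell=m$ and $w=\lambda$.

In the split case, identify $\mathrm M_m(D_p)$ with $\mathrm M_{2m}(k_p)$. Then $X^*=SX^\tr S^{-1}$, where $S$ is block diagonal with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Hence $X^*=X$ if and only if $S^{-1}X$ is skew-symmetric. We take $\ell=2m$, and expand $S^{-1}X$ in a $\QQ$-basis of $k$. Elements of $V_p$ are now $2m\times2$ matrices, and for (2) we let $w$ be the matrix with columns $\lambda,\lambda'$. Statement (1) follows from (2).
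\end{proof}

We fix $\fL$ to be the lattice of tuples with entries in $p^s\ZZ_p$, for a large $s$. As in Section~\ref{sec:completed}, we put $K=\exp\fL$, $\Lambda=\Lambda(K)$ and $\bar\fg=\fL/p\fL$. Let $\bar\fh_w\subseteq\bar\fg$ be the image of $\fh_w\cap\fL$.

\begin{lemma}\label{lem:constant}
Let $w$ be unimodular. Then $\bar\fh_{\gamma w}=\bar\fh_w$ for all $\gamma\in K$, and $\bar\fh_v=\bar\fh_w$ for all $v$ in a neighborhood of $w$ in $V_p$.
\end{lemma}
\begin{proof}
The adjoint action of $K$ preserves $\fL$ and is trivial on $\bar\fg$, which gives the first claim. A vector $v$ close to $w$ can be written as $gw$, with $g\in\mathrm{GL}_m(D_p)$ close to $1$. In the model~\eqref{eq:model}, the linear automorphism $X\mapsto g^*Xg$ of $\fg$ carries $\fh_v$ to $\fh_w$. For $g$ close enough to $1$, it preserves $\fL$ and is trivial on $\bar\fg$.
\end{proof}

\subsection{Modules induced from a stabilizer}

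\begin{defin}
Let $U\subseteq\bar\fg$ be a subspace and let $c\ge1$. We denote by $\cS(U,c)$ the class of $\Lambda$-modules with the following property: for every finitely generated submodule $N$, the closure of the image of $\Ch N$ under the restriction map $\bar\fg^*\to U^*$ has codimension at least $c$ in $U^*$.
\end{defin}

Since $\Lambda$ is Noetherian, \eqref{eq:ch} shows that $\cS(U,c)$ is closed under submodules, quotients, extensions and arbitrary direct sums.

\begin{lemma}\label{lem:induced}
Let $\Delta\le K$ be a subgroup with a finite classifying space, fixing a unimodular vector $w$. If $H_i(\Delta;\Lambda(\overline\Delta))$ has codimension at least $c$, then $H_i(\Delta;\Lambda)$ lies in $\cS(\bar\fh_w,c)$.
\end{lemma}
\begin{proof}
The stabilizer of $w$ in $K$ is $K_w=\exp(\fh_w\cap\fL)$. Since $\fh_w\cap\fL$ is a saturated Lie sublattice of $\fL$, the group $K_w$ is uniform. Moreover, the map $\gr\FF_p[[K_w]]\to\gr\FF_p[[K]]$ is the inclusion $\Sym\bar\fh_w\subseteq\Sym\bar\fg$.

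Put $N=H_i(\Delta;\Lambda(K_w))$. By~\ref{I1}, it has codimension at least $c$, and $H_i(\Delta;\Lambda)=\Lambda\otimes_{\Lambda(K_w)}N$. By~\eqref{eq:ch}, it is enough to show that the characteristic variety of this induced module maps into $\Ch N\subseteq\bar\fh_w^*$.

Reducing a lattice modulo $p$, we may assume $R=\FF_p$. Filtering $N$, we may assume that it is cyclic, say $N=\Lambda(K_w)/I$. The induced module is then $\Lambda/\Lambda I$, and the claim follows from the inclusion $\gr I\subseteq\gr(\Lambda I)$.
\end{proof}

\subsection{The gain in codimension}

By our choice of $\fL$, the elements of $\bar\fg\otimes F$ are tuples of $\ell\times\ell$ matrices over $F$ satisfying $X_t^\tr=\pm X_t$. For a subspace $W\subseteq\bar\fg\otimes F$ and a vector $\lambda\in\FF_p^\ell$, let
\[
W_\lambda=\{X\in W\mid X_t\lambda=0\text{ for all }t\}.
\]
It matters here that $\lambda$ has entries in the prime field, while $W$ need not be defined over it.

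\begin{lemma}\label{lem:linear}
Let $W\subseteq\bar\fg\otimes F$ be a subspace.
\begin{enumerate}
\item If $\dim W\ge1$, there is $\lambda\in\FF_p^\ell$ with $\dim W_\lambda\le\dim W-1$.
\item If $\dim W\ge2$, there is $\lambda\in\FF_p^\ell$ with $\dim W_\lambda\le\dim W-2$.
\item If $\dim W\ge3$, there are independent $\lambda,\lambda'\in\FF_p^\ell$ with $\dim(W_\lambda\cap W_{\lambda'})\le\dim W-3$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), one of the standard basis vectors works.

For (2), regard a tuple $X$ as a linear map $F^\ell\to(F^\ell)^T$. Take independent $X,Y\in W$. It suffices to find $\lambda\in\FF_p^\ell$ such that $X\lambda$ and $Y\lambda$ are independent, so suppose that there is none. Let $x_u$ and $y_u$ be the coordinates of these two maps, which are linear forms on $F^\ell$. The quadratic forms $x_uy_{u'}-x_{u'}y_u$ vanish on the standard basis vectors and on their pairwise sums. Hence they are all zero.

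Choose $u$ with $(x_u,y_u)\neq(0,0)$. If $x_u$ and $y_u$ were dependent, we could change the basis of the span of $X,Y$ so that $x_u\ne0=y_u$. Then every $y_{u'}$ would vanish, which is absurd since $Y\neq0$. So $x_u$ and $y_u$ are independent. By unique factorization, each pair $(x_{u'},y_{u'})$ is a scalar multiple of $(x_u,y_u)$. Therefore, for some $t$ and some nonzero column vector $z$, we have $X_t=zx_u$ and $Y_t=zy_u$, where the linear forms are viewed as row vectors. Since $X_t^\tr=\pm X_t$ and $Y_t^\tr=\pm Y_t$, both $x_u$ and $y_u$ are proportional to $z^\tr$. This is a contradiction.

For (3), take $\lambda$ as in (2). If $W_\lambda=0$, any $\lambda'$ independent of $\lambda$ works. Otherwise, apply (1) to $W_\lambda$; the resulting vector $\lambda'$ cannot be a multiple of $\lambda$.
\end{proof}

The next result is what drives the induction.

\begin{prop}\label{prop:gain}
Let $c\ge1$, and let $N$ be a finitely generated $\Lambda$-module which lies in $\cS(\bar\fh_w,c)$ for every unimodular $w$. Then $\codim N\ge c+\kappa$.
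\end{prop}
\begin{proof}
Let $Z$ be an irreducible component of $\Ch N$, with its reduced structure. Only finitely many subspaces $U=\bar\fh_w$ occur, since $\bar\fg$ is finite. For each of them, let $Z_U\subseteq U^*$ be the closure of the image of $Z$. Choose a smooth point $z\in Z$ whose image is a smooth point of every $Z_U$. This is possible because each condition defines a nonempty open subset of $Z$.

Let $W\subseteq\bar\fg\otimes F$ be the annihilator of the tangent space $T_zZ$, so that $\dim W=\codim Z$. Restriction to $U$ maps $T_zZ$ into a tangent space of $Z_U$, which has codimension at least $c$. The annihilator of the latter lies in $W$, and so
\[
\dim\bigl(W\cap(\bar\fh_w\otimes F)\bigr)\ge c\quad\text{for all unimodular }w.
\]
By Lemma~\ref{lem:coords}, it follows that $\dim W_\lambda\ge c$ for all nonzero $\lambda\in\FF_p^\ell$. In the split case, it also follows that $\dim(W_\lambda\cap W_{\lambda'})\ge c$ for all independent $\lambda,\lambda'$.

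In particular $W\ne0$. Lemma~\ref{lem:linear}~(1) gives $\dim W\ge c+1\ge2$, and then part (2) gives $\dim W\ge c+2\ge3$. In the split case, part (3) gives $\dim W\ge c+3$. We conclude by~\eqref{eq:ch}.
\end{proof}

\section{The complex of transverse subspaces}\label{sec:complex}

Let $\cV\subseteq V$ be a set of positive vectors. We call it \emph{dense} if the subspaces $P_v$, for $v\in\cV$, are dense among the positive definite $\beta$-dimensional subspaces of $\RR^{d,1}$. For $q\ge1$, let $\cT_q(\cV)$ be the simplicial complex whose simplices are the transverse subsets of $\cV$ with at most $q$ elements. This complex need not be locally finite, and group actions on it need not be cocompact.

We use the Klein model, in which $\HH^d$ is the open unit ball $B\subset\RR^d$. For a positive vector $v$, the space $P_v^\perp$ cuts out an affine subspace $A_v\subset\RR^d$ of codimension $\beta$ that meets $B$. Let $\nu_v\subseteq\RR^d$ be its Euclidean normal space, which is the projection of $P_v$ to the spatial coordinates. This projection is injective on positive definite subspaces. It follows that a set $\sigma$ is transverse if and only if the spaces $\nu_v$, for $v\in\sigma$, are independent and the subspaces $A_v$ have a common point in $B$.

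\begin{prop}\label{prop:connected}
If $\cV$ is dense and $\beta q\le d$, then $\cT=\cT_q(\cV)$ is $(q-2)$-connected.
\end{prop}
\begin{proof}
The complex is nonempty, so we may assume $q\ge2$. Let $g\colon\Sigma\to\cT$ be a simplicial map from a triangulated sphere of dimension at most $q-2$, and let $L$ be its image. We shall fill $g$ in $B$, and then approximate the filling in $\cT$.

\emph{Step 1: uniformly transverse directions.}
Since $\beta q\le d$, a generic choice of $\beta$-dimensional subspaces $\nu^1,\dots,\nu^q$ of $\RR^d$ has the following property. Whenever $\rho$ is a possibly empty simplex of $L$ and $I\subseteq\{1,\dots,q\}$ satisfies $|\rho|+|I|\le q$, the spaces $\nu_v$ for $v\in\rho$ and $\nu^\alpha$ for $\alpha\in I$ are independent. Choose compact neighborhoods $O_\alpha$ of the $\nu^\alpha$ in the Grassmannian, so small that the property persists when each $\nu^\alpha$ varies in $O_\alpha$.

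Say that $v\in\cV$ has \emph{color} $\alpha$ if $\nu_v\in O_\alpha$. Since $q\ge2$, no vertex has two colors, and the vertices of $L$ have none. Call $\sigma\subseteq\cV$ \emph{admissible} if $|\sigma|\le q$ and $\sigma$ is the union of a possibly empty simplex of $L$ with a set of vertices of distinct colors. The normal spaces of an admissible set are independent. By compactness, there is a constant $C$ with the following property: if $\sigma$ is admissible and every $A_v$ with $v\in\sigma$ passes within distance $\delta$ of a point $x$, then these subspaces have a common point within distance $C\delta$ of $x$.

\emph{Step 2: a filling in $B$.}
For each simplex $\eta$ of $\Sigma$, choose a point $x_\eta\in B$ lying on $A_v$ for all $v\in g(\eta)$. Define $\psi\colon\Sigma\to B$ by sending the barycenter of $\eta$ to $x_\eta$ and extending affinely over the barycentric subdivision. Since $B$ is convex, $\psi$ extends to a ball $\Delta$ bounded by $\Sigma$.

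Choose $\delta>0$ such that $2C\delta$ is smaller than the distance from $\psi(\Delta)$ to $\partial B$. Triangulate $\Delta$, refining the barycentric subdivision of $\Sigma$, so that $\psi(\tau)$ has diameter less than $\delta$ for each simplex $\tau$. Let $\cT_\tau$ be the complex of admissible sets $\sigma$ such that every $A_v$ with $v\in\sigma$ passes within distance $\delta$ of $\psi(\tau)$.

All these subspaces pass within $2\delta$ of any given point of $\psi(\tau)$. By Step 1, those belonging to one admissible set meet inside $B$. So $\cT_\tau$ is a subcomplex of $\cT$. Clearly $\cT_{\tau'}\subseteq\cT_\tau$ for $\tau'\subseteq\tau$. Moreover, $\cT_\tau$ is the $(q-1)$-skeleton of the join of a possibly empty subcomplex of $L$ with $q$ discrete sets, one for each color. These sets are nonempty because $\cV$ is dense. Hence $\cT_\tau$ is $(q-2)$-connected.

\emph{Step 3: approximation.}
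A vertex $y\in\Sigma$ of the fine triangulation lies in the interior of a barycentric simplex, given by a chain $\eta_0\subset\dots\subset\eta_r$. Choose a vertex $u$ of $\eta_0$, and set $g'(y)=g(u)$. All the points $x_{\eta_0},\dots,x_{\eta_r}$ lie on $A_{g(u)}$, so $\psi(y)\in A_{g'(y)}$.

If a fine simplex $\tau$ is contained in a simplex $\eta$ of $\Sigma$, then $g'$ sends its vertices into $g(\eta)$. Thus $g'$ is a simplicial map homotopic to $g$, and $g'(\tau)\subseteq\cT_\tau$ for each fine simplex $\tau\subseteq\Sigma$. Since $\dim\Delta\le q-1$ and each $\cT_\tau$ is $(q-2)$-connected, we can extend $g'$ over $\Delta$ by induction on skeleta, mapping each $\tau$ into $\cT_\tau$.
\end{proof}

\section{Codimension bounds and duality}\label{sec:proofs}

\subsection{The induction}

For $e\ge1$, put $f(e)=1+\kappa(e-1)/\beta$. Explicitly,
\[
f(e)=
\begin{cases}
2e-1&\text{in type I},\\
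(3e-1)/2&\text{in type II, in the split case},\\
e&\text{in type II otherwise}.
\end{cases}
\]
This function is increasing and depends only on $(k,D,p)$. It satisfies $e\le f(e)\le2e-1$ and $f(e+\beta)=f(e)+\kappa$.

\begin{thm}\label{thm:induction}
Assume~\eqref{eq:T}. For every $d$-manifold defined over $(k,D)$ and every $i$ with $0\le 2i<d$, we have $\codim H_i\ge f(d-2i)$.
\end{thm}
\begin{proof}
We argue by induction on $d$, and put $e=d-2i$.

Suppose that $i=0$. Then $H_0=R$ has codimension $\dim\overline\Gamma$. For $d=1$, this is at least $1=f(1)$ because $\Gamma$ is infinite. For $d\ge2$, it is at least $d(d+1)/2\ge2d-1\ge f(d)$ by~\eqref{eq:dim}. If $i\ge1$ and $e=1$, the statement is~\eqref{eq:T}.

We may thus assume $i\ge1$ and $e\ge\beta+1$, since $e$ is odd in type II. Let $K$ be the group chosen in Section~\ref{sec:char}, and assume, as we may, that $\overline\Gamma=K$. Put $c=f(e-\beta)\ge1$. By Proposition~\ref{prop:gain}, it suffices to prove that
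\begin{equation}\label{eq:goal}
H_i\in\cS(\bar\fh_w,c)\quad\text{for every unimodular }w\in V_p .
\end{equation}

Fix $w$, and let $\cV$ be the set of positive vectors $v\in V$ with $\bar\fh_v=\bar\fh_w$. By Lemma~\ref{lem:constant}, it is $\Gamma$-invariant and contains all positive vectors that are $p$-adically close to $w$. By weak approximation, $V$ is dense in $(V\otimes_k\RR)\times V_p$, so $\cV$ is dense in the sense of Section~\ref{sec:complex}. Since $\beta(i+1)\le2i+\beta<d$, Proposition~\ref{prop:connected} shows that $\cT=\cT_{i+1}(\cV)$ is $(i-1)$-connected.

Let $C_r$ be the free abelian group on the tuples $(v_0,\dots,v_r)$, with repetitions allowed, whose underlying set is a simplex of $\cT$. These groups form the ordered chain complex of $\cT$. Put $Z_{-1}=\ZZ$, and let $Z_r\subseteq C_r$ be the reduced cycles. For $0\le r\le i$, we have exact sequences of $\ZZ\Gamma$-modules
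\[
0\to Z_r\to C_r\to Z_{r-1}\to0,
\]
and hence exact sequences of $\Lambda$-modules
\[
\Tor_{i-r}^{\ZZ\Gamma}(\Lambda,C_r)\to\Tor^{\ZZ\Gamma}_{i-r}(\Lambda,Z_{r-1})\to\Tor^{\ZZ\Gamma}_{i-r-1}(\Lambda,Z_r).
\]
For $r=0$ the middle term is $H_i$, and for $r=i$ the last term is zero. So $H_i$ has a finite filtration by subquotients of the modules $\Tor_{i-r}^{\ZZ\Gamma}(\Lambda,C_r)$, with $0\le r\le i$. By Shapiro's lemma, each of these is a direct sum of modules
\[
H_{i-r}(\Gamma_\sigma;\Lambda),\qquad \sigma\text{ a simplex of }\cT\text{ with }1\le|\sigma|\le r+1 .
\]

Put $d'=d-\beta|\sigma|<d$. Since $\beta\le2$, we have
\begin{equation}\label{eq:numerics}
d'-2(i-r)\ \ge\ e-\beta+(2-\beta)r\ \ge\ e-\beta\ \ge\ 1 .
\end{equation}
In particular $d'\ge1$, and in type I we have $d'\ge d-i-1=e+i-1\ge2$. Thus $\Gamma_\sigma$ is the group of a $d'$-manifold defined over $(k,D)$. By~\eqref{eq:numerics} and the inductive hypothesis, $H_{i-r}(\Gamma_\sigma;\Lambda(\overline{\Gamma_\sigma}))$ has codimension at least $c$.

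The group $\Gamma_\sigma$ fixes a vector $v\in\cV$. Lemma~\ref{lem:induced} therefore shows that $H_{i-r}(\Gamma_\sigma;\Lambda)$ lies in $\cS(\bar\fh_v,c)=\cS(\bar\fh_w,c)$. This class is closed under direct sums, subquotients and extensions, so~\eqref{eq:goal} follows.
\end{proof}

Since~\eqref{eq:T} holds for $R=\QQ_p$, this proves Theorem~\ref{thm:bound}.

\subsection{Vanishing and nonvanishing}

\begin{prop}\label{prop:duality}
Assume~\eqref{eq:T}, and let $d\ge2$. Then
\begin{equation}\label{eq:both}
\codim H_i\ge d-2i\quad\text{and}\quad\codim H_i^\BM\ge d-2i\qquad\text{for all }i .
\end{equation}
Moreover, statements (1)--(4) of Theorem~\ref{thm:main} hold for the modules $H_i$ and for the modules $H_i^\BM$.
\end{prop}
\begin{proof}
The first inequality follows from Theorem~\ref{thm:induction}. The second follows from the first and Lemma~\ref{lem:boundary}. If $i<n$, then $d-2i>d-n-i$, so (2) is proved.

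For (1) and (3), let $H'_*$ and $H''_*$ be $H_*$ and $H_*^\BM$, in either order. By~\eqref{eq:duality}, the module $H'_j$ is filtered by subquotients of the modules $\Ext^a_\Lambda(H''_i,\Lambda)$ with $a+i=d-j$. If $i<j$, then $a<d-2i$, and such a term vanishes by~\eqref{eq:both}. If $j>n$, every term has $i\le d-j<j$. Hence $H'_j=0$, which is (1).

Now take $j=n$. The terms with $i<n$ vanish as before, and those with $i>n$ vanish by (1). For the same reason, no nonzero differential enters the term with $i=n$. So
\[
H'_n\subseteq\Ext_\Lambda^{d-2n}(H''_n,\Lambda).
\]
Since $\codim H''_n\ge d-2n$, statement (3) follows from~\ref{I2}.

For (4), let $c$ be the smallest codimension of any of the modules $H_0,\dots,H_d$, and let it be attained by $H_i$. It is finite because $H_0\neq0$. In the first spectral sequence~\eqref{eq:duality}, the terms with $a<c$ vanish. By~\ref{I2}, those with $a>c$ have codimension greater than $c$, while $\Ext^c_\Lambda(H_i,\Lambda)$ has codimension exactly $c$. A submodule of codimension $c$ of this last term therefore survives to the limit, and
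\[
\codim H^\BM_{d-c-i}\le c .
\]
Comparing with~\eqref{eq:both}, we get $d-2(d-c-i)\le c$, that is, $c\le d-2i$. In particular $i\le n$.

In type I and in the split case, we have $f(e)>e$ for $e>1$. So if $i<n$, Theorem~\ref{thm:induction} would give $c>d-2i$. It follows that $i=n$, and hence $H_n\ne0$. Finally, $H_n$ embeds in $H_n^\BM$ by Lemma~\ref{lem:boundary}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:duality} with $R=\QQ_p$, for which~\eqref{eq:T} holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cycles}]
Let $I_j$ be the image of $H_i(M_j;\ZZ_p)$ in $Q=H_i(M;\ZZ_p)/\mathrm{torsion}$. These are closed subgroups, and they decrease with $j$. By compactness, their intersection is the image of $\tH_i$. This image is zero, because $\tH_i[1/p]=0$. By compactness again, $I_j$ is contained in the open subgroup $p^rQ$ for large $j$. An element of $H_i(M;\ZZ)/\mathrm{torsion}$ that lies in $p^rQ$ is divisible by $p^r$.
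\end{proof}

\subsection{Integral coefficients}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
Take $R=\FF_p$. By~\eqref{eq:rank}, the condition on Betti numbers is equivalent to~\eqref{eq:T}. We may assume that $\overline\Gamma=K$ is uniform. There are exact sequences
\begin{equation}\label{eq:uct}
0\to\tH_i/p\tH_i\to H_i\to\tH_{i-1}[p]\to0,
\end{equation}
and likewise for Borel--Moore homology.

Assume~\eqref{eq:T}. By Proposition~\ref{prop:duality}, we have $H_i=0$ for $i>n$. By~\eqref{eq:uct} and Nakayama's lemma, $\tH_i=0$ for $i>n$, and $\tH_n$ has no $p$-torsion. By~\eqref{eq:both} and Lemma~\ref{lem:modp}, we have $\codim\tH_i\ge d-2i>d-n-i$ for $i<n$. Finally, Lemma~\ref{lem:modp} and Theorem~\ref{thm:main} give $\codim\tH_n=\codim\tH_n[1/p]=d-2n$. The same argument applies to $\tH_i^\BM$.

Conversely, suppose that Conjecture~\ref{conj:ce} holds for a manifold of dimension $2n+1\ge3$. By Lemma~\ref{lem:modp}, the module $\tH_n/p\tH_n$ is torsion over $\FF_p[[K]]$. The module $\tH_{n-1}[p]$ has codimension greater than $2$ over $\ZZ_p[[K]]$, so it is also torsion over $\FF_p[[K]]$. By~\eqref{eq:uct}, the module $H_n$ is torsion.
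\end{proof}

\begin{remark}
The hypothesis $c\ge1$ in Proposition~\ref{prop:gain} cannot be dropped, as the module $N=\Lambda$ shows. This is why the method improves a torsion statement but cannot produce one, and why~\eqref{eq:T} has to be supplied separately. As far as we know, for $R=\FF_p$ it is open even in dimension $3$; see~\cite{ce-3}.
\end{remark}

\begin{remark}
The inequality~\eqref{eq:numerics} uses that the rational subspaces have codimension at most $2$. This is the reason why the trialitarian manifolds are not covered, and why the argument does not apply as it stands to a general semisimple group.
\end{remark}

Two further questions remain within the present setting. The first is whether $\tH_n[1/p]$ is nonzero in type II when $D$ ramifies above $p$. Our proof of nonvanishing would apply as soon as $\codim H_i>d-2i$ for all $i<n$, so the bound of Theorem~\ref{thm:bound} falls short by exactly one. The second is the true codimension below the middle degree, which we do not expect to be linear in $d-2i$. It would be natural to ask whether $\codim\tH_i[1/p]$ is always at least $\dim\mathrm{SO}(d-2i+1)$. This value is attained for $i=n$ in the situation of Theorem~\ref{thm:main}~(4), and for $i=0$ when $k=\QQ$.

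\end{document}
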